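# On the Exact Error and the Minimax Optimality of Empirical Integral Probability Metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** An integral probability metric (IPM) is usually estimated by evaluating it at the empirical distributions. Two questions about this plug-in estimator are answered.

First, its exact error is found for the Wasserstein distance and the Dudley metric in the plane. For every norm on $\mathbb R^2$ and every compactly supported distribution, the distance between the empirical and the true distribution, multiplied by $\sqrt{n/\log n}$, converges almost surely. The limit is identified through a Monge–Ampère equation on the dual unit ball. The order $\sqrt{\log n/n}$ goes back to Ajtai, Komlós and Tusnády, and the existence of a limit is a long-standing question.

Second, the plug-in estimator is compared with all other estimators, for an arbitrary function class. With $n\log^3n$ observations it is as accurate, up to a universal constant, as the minimax estimator with $n$ observations. The exponent $3$ cannot be lowered.

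## I. Introduction

Let $\mathcal F$ be a class of measurable functions on a space $M$. The associated IPM is
$$\gamma_{\mathcal F}(P,Q):=\sup_{f\in\mathcal F}|Pf-Qf|.$$
On a metric space, the class $\{\|f\|_L\le1\}$ gives the Wasserstein distance $W$, and $\{\|f\|_\infty+\|f\|_L\le1\}$ gives the Dudley metric $\beta$. Total variation and maximum mean discrepancy (MMD) are further examples.

Sriperumbudur *et al.* [1] studied the estimator $\gamma_{\mathcal F}(P_n,Q_n)$, where $P_n$ and $Q_n$ are empirical distributions. They bounded its error by Rademacher complexities and deduced rates for $W$, $\beta$ and MMD. They left open whether the estimator is minimax optimal. We ask how large its error really is, and how much any other estimator can gain.

### A. Earlier Work

*1) Size of the error.* For the uniform distribution on the square, $\mathbb EW(P_n,P)$ has order $\sqrt{\log n/n}$ [2]. The upper bound holds for all distributions on the square [3], [4]. In dimension at least three, limit constants are obtained by subadditivity [5], [6]. That argument breaks down in the plane, where all scales contribute, and the existence of a limit is posed as a problem in [7, Ch. 4].

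For the quadratic cost, the planar constant was predicted by Caracciolo *et al.* [8] and established by Ambrosio, Stra and Trevisan [9]; see [10] for non-uniform densities. These works reduce the problem to Poisson's equation, a step that is special to the quadratic cost. We know of no earlier proof that the limit exists for $W$.

*2) Optimality.* The plug-in estimator is rate optimal for MMD [11]. Nearly matching lower bounds are known for $W$ [12], for Hölder classes [13] and for some neural networks [14]. For total variation on a finite set, better estimators save a factor $\log n$ in sample size [15], [16].

For a general class, Bun, Desai and Ferreira Pinto [17] bound the cost of identity testing from below through the Rademacher complexity, with a quadratic loss in sample size. Aiyer *et al.* [18] relate the possibility of evaluating an IPM to the fat-shattering dimension.

### B. Contributions

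*1) The planar constant.* In Section II we prove that
$$\sqrt{n/\log n}\;W(P_n,P)\to\kappa\int\sqrt p,$$
where $p$ is the density of the absolutely continuous part of $P$ and $\kappa$ is identified. No regularity of $P$ is needed, and $\beta$ has the same limit.

Building a test function scale by scale, with a stopping rule, is the idea of [2]. Flows given by an elliptic equation come from [8], [9], and the passage to general $P$ follows [5], [6]. The new step is to let the coefficients of the elliptic equation at each scale depend on the coarser scales. This produces two stochastic control problems with the same value.

*2) A sharp minimax comparison for every IPM.* In Section III we show that no estimator saves more than a factor $\log^3n$ in sample size, whatever $\mathcal F$ is. We also construct classes for which this saving occurs, so the factor $\log n$ familiar from total variation is not the general limit. The proofs use two fuzzy hypotheses and approximation by smooth functions, as in [19], [20], [16]. Since nothing is known about the shape of $\gamma_{\mathcal F}$, the hypotheses have to perturb all scales at once.

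### C. Notation

For a signed measure $\mu$, write $\|\mu\|_{\mathcal F}:=\sup_{f\in\mathcal F}|\mu f|$, and $\|\mu\|_W$ when $\mathcal F$ is the class of 1-Lipschitz functions. Its total variation norm is $\|\mu\|_1$. The Euclidean norm is $|\cdot|$, and $\sigma_i$ are independent random signs. Constants $c,C>0$ may change from line to line. Auxiliary symbols are local to their section. Quoted results are collected in Appendix F.

## II. The Wasserstein Distance and the Dudley Metric in the Plane

Let $\mathbb R^2$ carry a norm $\|\cdot\|$ with dual unit ball $K$. A Lipschitz function is then 1-Lipschitz exactly when its gradient lies in $K$ almost everywhere. By Theorem 11 there is a unique concave function $w$, continuous on $K$ and smooth and positive inside, such that
$$\det D^2w=\frac4{w^2}\ \text{ in }\operatorname{int}K,\qquad w=0\ \text{ on }\partial K. \tag{1}$$
Put $\kappa:=w(0)/\sqrt{8\pi}$.

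**Theorem 1 (Exact error in the plane).** *Let $P$ be a compactly supported distribution on $\mathbb R^2$, and let $p$ be the density of its absolutely continuous part. Let $P_n,P_n'$ be the empirical distributions of two independent samples from $P$. For $\gamma=W$ and for $\gamma=\beta$, almost surely and in mean,*
$$\sqrt{\frac n{\log n}}\,\gamma(P_n,P)\to\kappa\int\sqrt p,\qquad \sqrt{\frac n{\log n}}\,\gamma(P_n,P'_n)\to\sqrt2\,\kappa\int\sqrt p .$$

**Remark 2.** For the Euclidean norm, (1) is the ordinary differential equation $w^2w'w''=4s$ on $[0,1)$. Numerical integration, which the proofs do not use, gives $w(0)\approx1.205$ and $\kappa\approx0.240$. The flow given by Poisson's equation corresponds to the larger value $1/4$.

We outline the argument. A flow that transports the sampling noise is a sum of contributions from order $\log n$ scales. At a fixed point, the partial sums form a martingale. The covariance of each increment can be given any shape, but its determinant is fixed. The least expected cost therefore solves $\partial_tV=\sqrt{\det D^2V}$ with $V(0,\cdot)=\|\cdot\|$.

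Dually, the gradient of a test function is a martingale confined to $K$, whose best expected gain is $\sqrt t\,w$. The two value functions are related by a Legendre transform, so the bounds match.

### A. Two Lemmas

Call a norm *regular* if it is $C^2$ away from $0$ and $K$ is a union of closed discs of a common radius.

**Lemma 3.**

*(i) $w$ is maximal at $0$. The number $w(0)$ increases with $K$, and is multiplied by $\lambda$ when $K$ is replaced by $\lambda K$.*

*(ii) For every $\varepsilon>0$ there is a regular norm between $\|\cdot\|$ and $(1+\varepsilon)\|\cdot\|$.*

*(iii) For a regular norm, $V(t,u):=\max_{q\in K}\,(q\cdot u+\sqrt t\,w(q))$ is smooth for $t>0$. Its Hessian in $u$ is positive definite, and*
$$\partial_tV=\sqrt{\det D^2V}\le\frac{w(0)}{2\sqrt t},\qquad V(t,u)\ge\|u\|,\qquad V(1,0)=w(0).$$
*Moreover, for each $u\ne0$ there is $q_u$ such that $\|u+y\|\le\|u\|+q_u\cdot y+C|y|^2/|u|$ for all $y$.*

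*Proof:* See Appendix A. ∎

The next lemma treats one scale. Say that a vector field $u$ *carries* a signed density $h$ if $\int u\cdot\nabla f=\int hf$ for all Lipschitz $f$. In that case $\|h\|_W\le\int\|u\|$.

Divide $I:=[0,1]^2$ into $L^2$ equal cells $c$, where $L$ is a power of two, and put $\tau:=(\log L)/(4\pi)$. For $z=(z_c)$ with $\sum_cz_c=0$, let $\zeta_z:=L\sum_cz_c1_c$. Let $\Pi$ be the orthogonal projection of $\mathbb R^{L^2}$ onto such vectors. A bar over a field denotes averaging over each cell.

**Lemma 4 (One scale).** *Let $\mathcal H$ be a compact set of positive definite matrices, and let $\varepsilon>0$. For all large $L$ and each $H\in\mathcal H$, there are linear maps $z\mapsto u_z$ and $z\mapsto g_z$ with the following properties.*

*The field $u_z$ is supported in $I$ and carries $\zeta_z$. The function $g_z$ is smooth and supported in the interior of $I$. The quantities $|u_z|$, $|\nabla g_z|$ and $|D^2g_z|$ are at most $C(L,\mathcal H,\varepsilon)|z|$. If $Z$ is centered with covariance $\theta\Pi$, then*
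$$\mathbb E\!\int\bar u_Z\cdot H\bar u_Z\le2(1+\varepsilon)\theta\tau\sqrt{\det H},\qquad \mathbb E\!\int|u_Z-\bar u_Z|^2\le\varepsilon\theta\tau, \tag{2}$$
$$\mathbb E\!\int g_Z\zeta_Z\ge2(1-\varepsilon)\theta\tau,\qquad \mathbb E\!\int\nabla g_Z\cdot H\nabla g_Z\le2\theta\tau\sqrt{\det H}. \tag{3}$$

*Proof:* See Appendix B. ∎

### B. The Uniform Distribution

Let $\|\mu\|_0$ be the supremum of $|\mu f|$ over 1-Lipschitz functions that vanish outside $I$. Let $U$ be the uniform distribution on $I$.

**Proposition 5.** *Let $X_1,\dots,X_n$ be i.i.d. with law $U$, let $s_i\in\{\pm1\}$ be deterministic, and let $\nu:=n^{-1/2}\sum_is_i(\delta_{X_i}-U)$. Then $\mathbb E\|\nu\|_W/\sqrt{\log n}$ and $\mathbb E\|\nu\|_0/\sqrt{\log n}$ both converge to $\kappa$, uniformly in the $s_i$.*

*Proof:* Since $\|\nu\|_0\le\|\nu\|_W$, we bound $\|\nu\|_W$ from above and $\|\nu\|_0$ from below. In each part we fix a small $\varepsilon$, then a set $\mathcal H$, then $L$ as in Lemma 4, and let $n\to\infty$. Constants $C$ depend only on the norm. Constants $C_*$ may also depend on $\varepsilon$ and $L$.

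*Decomposition into scales.* Put
$$J:=\Big\lfloor\frac{\log n}{2\log L}\Big\rfloor,\qquad T:=J\tau\sim\frac{\log n}{8\pi},\qquad t_m:=1-\frac mJ .$$
The squares of level $m$ are the grid squares of side $L^{-m}$. Let $\mathcal G_m$ record which of them contains each $X_i$. Put $\mu_m:=\mathbb E[\nu\mid\mathcal G_m]$, so that $\mu_0=0$.

For a square $B$ of level $m<J$, let $\varphi_B$ be the homothety from $B$ onto $I$. Define a vector indexed by the children $c$ of $B$:
$$Z_{B,c}:=L^{m+1}\big(\nu(c)-L^{-2}\nu(B)\big).$$
On $B$, the measure $\mu_{m+1}-\mu_m$ has density $L^m\zeta_{Z_B}\circ\varphi_B$. This density is carried by $u_{Z_B}\circ\varphi_B$.

Given $\mathcal G_m$, the vector $Z_B$ is centered and exchangeable. Its covariance is $\rho_B\Pi$, where $\rho_B:=L^{2m}\#\{i:X_i\in B\}/n$. Unconditionally, each coordinate is a sum of independent centered terms, bounded by $1$ and of total variance at most $1$. Hence
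$$\mathbb E\rho_B=1,\qquad \mathbb E|\rho_B-1|\le L^{m-J},\qquad \mathbb E|Z_B|^4\le C_*. \tag{4}$$
Finally, let $x$ be an independent uniform point of $I$, and let $B_m$ be its square of level $m$.

*Upper bound.* By Lemma 3(i) and (ii), we may assume that the norm is regular. Let $\mathcal H$ consist of the identity and the matrices $D^2V(t,u)$ with $\varepsilon\le t\le1$ and $|u|\le1/\varepsilon$. Define
$$Y_0:=0,\qquad Y_{m+1}:=Y_m+T^{-1/2}\,\bar u_{Z_B}(\varphi_B(x)),\qquad B=B_m .$$
The matrix used in Lemma 4 is chosen as follows. Let $m_*$ be the first $m$ with $|Y_m|>1/\varepsilon$ or $t_m<\varepsilon$. Take $H=D^2V(t_m,Y_m)$ if $m<m_*$, and the identity otherwise.

Because of the averaging, $Y_0,\dots,Y_m$ depend only on $\mathcal G_m$ and $B_m$. So $H$ is constant on $B_m$, and $(Y_m)$ is a martingale for the filtration generated by $\mathcal G_m$ and $B_m$.

The sum of the fields $u_{Z_B}\circ\varphi_B$ over all squares of level less than $J$ carries $\mu_J$. At each point, the differences $u-\bar u$ of distinct levels are orthogonal random variables. Also $\|\nu-\mu_J\|_W\le C\sqrt n\,L^{-J}\le C_*$. The second bound in (2) therefore gives
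$$\mathbb E\|\nu\|_W\le C_*+\sqrt T\,\big(\mathbb E\|Y_J\|+C\sqrt\varepsilon\big). \tag{5}$$

For $m<m_*$, put $y:=Y_{m+1}-Y_m$. Taylor's formula, with derivatives taken at $(t_m,Y_m)$, gives
$$V(t_{m+1},Y_{m+1})-V(t_m,Y_m)\le-\frac{\partial_tV}J+\nabla V\cdot y+\frac12\,y\cdot Hy+C_*\big(|y|^3+J^{-3/2}\big).$$
For $|y|>1$ this holds because $V$ is Lipschitz.

The linear term has conditional mean zero. By (2) and Lemma 3(iii), the quadratic term has conditional mean at most $(1+\varepsilon)\rho_B\,\partial_tV/J$. By (4), the remainder has mean at most $C_*J^{-3/2}$. Sum over $m<m_*$, using (4) and $\sum_{m<J}(2J\sqrt{t_m})^{-1}\le1$:
$$\mathbb E\|Y_{m_*}\|\le\mathbb EV(t_{m_*},Y_{m_*})\le(1+\varepsilon)w(0)+o(1).$$

From time $m_*$ on, each increment has conditional second moment at most $4\rho_B/J$. Thus $Y_J-Y_{m_*}$ is conditionally centered and has second moment at most $4$. There are two cases.

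- On the event $t_{m_*}<\varepsilon$, at most $\varepsilon J$ steps remain. They add at most $C\sqrt\varepsilon$ to the expected norm.
- Otherwise $|Y_{m_*}|>1/\varepsilon$. By the last inequality of Lemma 3(iii), the remaining steps add at most $C\varepsilon$.

Hence $\mathbb E\|Y_J\|\le w(0)+C\sqrt\varepsilon+o(1)$. Inserting this in (5) and letting $\varepsilon\to0$ proves the upper bound.

*Lower bound.* Let $\mathcal H$ consist of the matrices $-\sqrt t\,D^2w(q)$ with $\varepsilon\le t\le1$ and $w(q)\ge\varepsilon$. Truncate the noise by setting $Z'_B:=Z_B1\{|Z_B|\le J^{1/8}\}$.

Given $\mathcal G_m$, this vector is exchangeable and its coordinates sum to zero. It is therefore centered, with covariance $\theta_B\Pi$ for some $\theta_B\le\rho_B$. By (4),
$$\mathbb E|\theta_B-1|\le C_*J^{-1/4}+L^{m-J}. \tag{6}$$

We define $f_0:=0$ and $f_{m+1}:=f_m+h_m$ recursively. For $B$ of level $m$, let $q_B$ be the value of $\nabla f_m$ at the center of $B$. Call $B$ *active* if $t_m\ge\varepsilon$ and $w(q_B)\ge\varepsilon$. On an active square put
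$$a_B:=\frac{w(q_B)}{2\sqrt{t_m}},\qquad H:=-\sqrt{t_m}\,D^2w(q_B),\qquad h_m:=a_BT^{-1/2}L^{-m}\,g_{Z'_B}\circ\varphi_B .$$
By (1), $\sqrt{\det H}=1/a_B$. On all other squares put $a_B:=0$ and $h_m:=0$.

With $\eta:=C_*J^{-3/8}$, we have $|\nabla h_m|\le\eta$ and $|D^2h_m|\le\eta L^m$ everywhere. Summing a geometric series, $\nabla f_m$ oscillates by at most $2\eta$ on each square of level $m$.

On an active square, $\nabla f_{m+1}$ therefore stays within $3\eta$ of $q_B$. On other squares the gradient does not change. By induction, for large $n$, all the gradients lie in the compact convex set $\{w\ge\varepsilon/2\}\subset\operatorname{int}K$. In particular, $f_J$ is admissible for $\|\cdot\|_0$.

The function $h_m$ is $\mathcal G_{m+1}$-measurable and is centered given $\mathcal G_m$. Hence $\mathbb E\,\nu h_m=\mathbb E\,(\mu_{m+1}-\mu_m)h_m$. Since $Z'_BZ_B^\top=Z'_BZ_B'^\top$, the first bound in (3) gives
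$$\mathbb E\|\nu\|_0\ge\mathbb E\,\nu f_J\ge(1-\varepsilon)\sqrt T\,G,\qquad G:=\frac2J\sum_{m<J}\mathbb E[a_{B_m}\theta_{B_m}]. \tag{7}$$

To bound $G$, put $A_m:=\mathbb E[\sqrt{t_m}\,w(\nabla f_m(x))]$, and consider a step with $t_m\ge\varepsilon$.

On an active square, expand $w$ to second order around $\nabla f_m(x)$. The linear term is conditionally centered. Replacing the Hessian by $D^2w(q_B)$ costs at most $C_*\eta|\nabla h_m|^2$, whose mean is $o(1/J)$. By (3), the quadratic term causes a conditional mean decrease of at most
$$a_B^2\,\theta_B\,\frac\tau T\sqrt{\det H}=\frac{a_B\theta_B}J .$$
The change from $t_m$ to $t_{m+1}$ causes a decrease of $a_B/J+o(1/J)$.

On an inactive square, $\nabla f_m$ does not change and $w(\nabla f_m)\le2\varepsilon$. Altogether,
$$A_m-A_{m+1}\le\frac1J\,\mathbb E[a_{B_m}(1+\theta_{B_m})]+2\varepsilon\big(\sqrt{t_m}-\sqrt{t_{m+1}}\big)+o(1/J),$$
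uniformly in $m$. We have $A_0=w(0)$, and $A_m\le\sqrt\varepsilon\,w(0)$ as soon as $t_m<\varepsilon$. Summing and using (6) gives
$$G\ge(1-\sqrt\varepsilon)\,w(0)-2\varepsilon-o(1).$$
Insert this in (7) and let $\varepsilon\to0$. ∎

### C. General Distributions

*Proof of Theorem 1:* Let $X_i$ be i.i.d. with law $P$, and put $\nu_n^P:=\sum_{i\le n}s_i(\delta_{X_i}-P)$. We show that $\mathbb E\|\nu_n^P\|/\sqrt{n\log n}\to\kappa\int\sqrt p$, uniformly in the signs, in the norms that define $W$ and $\beta$. Taking all $s_i=1$ gives the first limit in expectation. Taking $2n$ points and balanced signs gives the second.

*Step 1: stability.* Let $P$ be supported in $I$, and put $\delta:=\|P-U\|_1/2$. Write $P=(1-\delta)R+\delta P'$ and $U=(1-\delta)R+\delta U'$ with probability measures $R,P',U'$.

Couple $X_i\sim P$ with $X'_i\sim U$ through independent Bernoulli$(\delta)$ variables $e_i$. The two points coincide if $e_i=0$, and have laws $P'$ and $U'$ if $e_i=1$. Then
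$$\nu_n^P-\nu_n^U=\sum_is_ie_i(\delta_{X_i}-P')-\sum_is_ie_i(\delta_{X'_i}-U')+\sum_is_i(e_i-\delta)(P'-U').$$
Apply Theorem 12 conditionally on the $e_i$, separately to each sign. The expected $W$-norm of the difference is at most $C\sqrt{\delta n\log(n+1)}+C\sqrt n$.

By Proposition 5, both $\mathbb E\|\nu_n^P\|_W$ and $\mathbb E\|\nu_n^P\|_0$, divided by $\sqrt{n\log n}$, are therefore within $C\sqrt\delta+o(1)$ of $\kappa$.

*Step 2: localization.* Cover the support of $P$ by finitely many half-open dyadic squares $B$ of side $h$. When $P(B)>0$, let $P_B$ be the conditional law on $B$. Let $\delta_B$ be half its $\|\cdot\|_1$-distance from the uniform law on $B$. Then
$$\nu_n^P=\sum_B\ \sum_{i:X_i\in B}s_i(\delta_{X_i}-P_B)+\sum_B\sum_is_i\big(1\{X_i\in B\}-P(B)\big)P_B .$$
For fixed $h$, the second double sum has expected $W$-norm $O(\sqrt n)$. In the first, condition on the squares that contain the $X_i$, and apply Step 1 to each rescaled square.

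For an upper bound we use the triangle inequality. For a lower bound we add up test functions that vanish outside the individual squares. Their sum is 1-Lipschitz and bounded by $Ch$. So, for either metric, all limit points of the normalized expectation lie between
$$\frac1{1+Ch}\sum_Bh\sqrt{P(B)}\,\big(\kappa-C\sqrt{\delta_B}\big)\qquad\text{and}\qquad\sum_Bh\sqrt{P(B)}\,\big(\kappa+C\sqrt{\delta_B}\big).$$

The step functions equal to $P(B)/h^2$ and to $P(B)\delta_B/h^2$ on $B$ converge almost everywhere to $p$ and to $0$, by Lebesgue's differentiation theorem. Their square roots are bounded in $L^2$ on a bounded set, so they converge in $L^1$. Hence both bounds tend to $\kappa\int\sqrt p$ as $h\to0$.

*Step 3: modes of convergence.* In each case, $n$ times the distance is the norm $S_n$ of a sum of $n$ i.i.d. centered terms of bounded norm. McDiarmid's inequality gives
$$\Pr\big(|S_n-\mathbb ES_n|>\varepsilon\sqrt{n\log n}\big)\le2n^{-c\varepsilon^2},\qquad \operatorname{Var}S_n\le Cn.$$
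This yields convergence in mean, and almost sure convergence along $n_k:=\lceil(1+\varepsilon)^k\rceil$.

Consider the largest norm of a partial sum of the terms with indices in $(n_k,n_{k+1}]$. By Doob's inequality and Theorem 12, its mean is at most $C\sqrt{\varepsilon n_k\log n_k}$ for large $k$. It obeys the same type of concentration bound. The Borel–Cantelli lemma and $\varepsilon\to0$ complete the proof. ∎

## III. Minimax Optimality for Arbitrary Function Classes

Let $\mathcal F$ have oscillation $\Delta:=\sup_{f,x,y}|f(x)-f(y)|\in(0,\infty)$. To make suprema measurable, assume that every member of $\mathcal F$ is the pointwise limit of a sequence from one countable subclass. Define
$$\mathcal E_N:=\sup_{P,Q}\mathbb E\,|\gamma_{\mathcal F}(P_N,Q_N)-\gamma_{\mathcal F}(P,Q)|,\qquad \mathcal M_n:=\inf_{\hat\gamma}\sup_{P,Q}\mathbb E\,|\hat\gamma-\gamma_{\mathcal F}(P,Q)|,$$
where $\hat\gamma$ uses $n$ observations from each distribution.

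Let $\mathcal M_n^\circ:=\sup_Q\inf_{\hat\gamma}\sup_P\mathbb E\,|\hat\gamma-\gamma_{\mathcal F}(P,Q)|$ be the risk when $Q$ is known. Then $\mathcal M_n^\circ\le\mathcal M_n\le\mathcal E_n$. All constants in this section are universal.

**Theorem 6 (Near optimality of every empirical IPM).** *For every $\mathcal F$, $n\ge2$ and $N\ge1$,*
$$\mathcal E_N\le C\bigg(1+\sqrt{\frac{n\log^3n}N}\bigg)\mathcal M_n^\circ .$$
*In particular, $\mathcal E_{\lceil n\log^3n\rceil}\le C\mathcal M_n$ and $\mathcal E_n\le C(\log n)^{3/2}\mathcal M_n$.*

**Theorem 7 (The exponent is sharp).** *For every $n\ge2$ there is a class $\mathcal F$ on a finite set such that*
$$\mathcal E_N\ge c\sqrt{\frac{n\log^3n}N}\;\mathcal M_n\qquad\text{for all }N\ge n .$$

Thus the largest possible value of $\mathcal E_n/\mathcal M_n$ has order exactly $(\log n)^{3/2}$.

### A. Three Lemmas

Fix $o\in M$ and subtract constants so that $f(o)=0$ for all $f\in\mathcal F$. This does not change $\gamma_{\mathcal F}$. In this section, write $\|\cdot\|:=\|\cdot\|_{\mathcal F}$ and
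$$S(N):=\sup_{x_1,\dots,x_N}\mathbb E\Big\|\sum_{i\le N}\sigma_i\delta_{x_i}\Big\|,\qquad R_N:=\frac{S(N)}N,\qquad r(N):=\frac{S(N)}{\sqrt N}.$$
So $R_N$ is the worst-case Rademacher complexity. Part (ii) below is a version of the classical fact that type 2 can be tested on vectors of equal norm [21].

**Lemma 8.**

*(i) $R_N$ is nonincreasing, $r(1)\ge\Delta/2$, and $r(N)\le Cr(N')$ for $N\le N'$.*

*(ii) If $\xi_i$ are independent and centered, and $\sum_i\Pr(\xi_i\ne0)\le m$ for an integer $m\ge1$, then*
$$\mathbb E\Big\|\sum_i\xi_i\delta_{x_i}\Big\|\le11\,r(m)\Big(\sum_i\mathbb E\xi_i^2\Big)^{1/2}.$$

*(iii) $R_N/5\le\mathcal E_N\le4R_N$, and $\mathcal M_n^\circ\ge c\Delta/\sqrt n$.*

*Proof:* See Appendix C. ∎

A *prior* is a law $\pi$ of a pair $(\lambda,\xi)$ such that $\lambda\ge0$ takes finitely many values, $\xi\ge-\lambda$ and $\mathbb E\xi=0$. Let $\tilde\pi$ be the law of $(\lambda,Z)$, where $Z$ is conditionally Poisson with mean $\lambda+\xi$. Given $x_1,\dots,x_N$, put
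$$\Phi(\pi):=\mathbb E\Big\|\sum_{i\le N}\xi_i\delta_{x_i}\Big\|,\qquad(\lambda_i,\xi_i)\ \text{i.i.d. with law }\pi .$$

**Lemma 9.** *Suppose that the priors $\pi$ and $\pi'$ both satisfy $N\,\mathbb E(\lambda+\xi^2)\le10n$, and that $\|\tilde\pi-\tilde\pi'\|_1\le1/N$. Then $|\Phi(\pi)-\Phi(\pi')|\le Cn\mathcal M_n^\circ$.*

*Proof:* See Appendix D. ∎

The last lemma shows that frequent small perturbations of a Poisson mean can be imitated by rare large ones. Put $A_a:=\delta_a+\delta_{-a}-2\delta_0$.

**Lemma 10.** *Let $D\ge1$, $0<a\le\min(\lambda,1/D)$ and $b^2:=(1+D\lambda)/D^2$. There is a signed measure $\Gamma$ on $[-\lambda,\infty)$ with $\int d\Gamma=\int\xi\,d\Gamma=0$ such that*
$$\int(b^2+\xi^2)\,d|\Gamma|\le Ca^2,\qquad \Big\|\int\operatorname{Poi}(\lambda+\xi)\,d(\Gamma-A_a)(\xi)\Big\|_1\le Ce^{-cD}.$$

*Proof:* See Appendix E. ∎

The last bound remains true if $\lambda$ is increased while $\Gamma$ is kept, because this amounts to convolution with a Poisson law.

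### B. The Lower Bound

*Proof of Theorem 6:* For bounded $n$, the claim follows from $R_N\le\Delta$ and Lemma 8(iii). So let $n$ be large. Take $D$ to be a constant multiple of $\log n$, large enough that the last bound in Lemma 10 is at most $n^{-5}$. Put $N_0:=\lceil nD\rceil$.

For each $N$ considered below, choose $x_1,\dots,x_N$ with $\mathbb E\|\sum_i\sigma_i\delta_{x_i}\|\ge S(N)/2$. Suppose that the law of $\xi$ dominates $t(\delta_a+\delta_{-a})$. Then $\xi$ equals $a\sigma$ with probability $2t$, and is otherwise a centered variable independent of $\sigma$. Jensen's inequality, conditionally on the signs, gives
$$\Phi(\pi)\ge t\,a\,S(N). \tag{8}$$

*Step 1: $R_{N_0}\le C(\log n)\mathcal M_n^\circ$.* Let $N:=N_0$, $a:=1/D$, $J:=\lceil\log_4N\rceil$ and $\lambda_k:=4^ka$. Put $\Gamma_0:=A_a$. For $1\le k\le J$, let $\Gamma_k$ be given by Lemma 10 with $\lambda=\lambda_k$. Then
$$\|\Gamma_k\|_1\le C4^{-k},\qquad \int|\xi|\,d|\Gamma_k|\le C2^{-k}a,\qquad \int\xi^2\,d|\Gamma_k|\le Ca^2 .$$
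Let $B_k$ be $|\Gamma_k|+|\Gamma_{k-1}|$ plus an atom at $2^ka$ or $-2^ka$, chosen so that $\int\xi\,dB_k=0$. It is supported in $[-\lambda_k,\infty)$. For some constant $C_1$, its mass is at most $C_14^{-k}$ and its second moment is at most $C_1a^2$.

Choose $\eta$ of order $1/J$ such that $\eta JC_1\le10^{-4}$ and $1/(4\eta)$ is an integer. For $0\le t\le1/4$ and $s\in\{0,1\}$, define
$$\pi_{t,s}:=\delta_{\lambda_0}\otimes(c_0\delta_0+tA_a)+\eta\sum_{k=1}^J\delta_{\lambda_k}\otimes\big(B_k+s(\Gamma_k-\Gamma_{k-1})\big),$$
where $c_0:=1-\eta\sum_k\|B_k\|_1\ge1/2$. These are priors with $\mathbb E\lambda\le2a$ and $\mathbb E\xi^2\le3a^2$.

With base mean $\lambda_k$, both $\Gamma_k$ and $\Gamma_{k-1}$ imitate $A_a$ up to $n^{-5}$. So Lemma 9 applies and gives
$$|\Phi(\pi_{t,1})-\Phi(\pi_{t,0})|\le Cn\mathcal M_n^\circ .$$

Now $\Phi$ depends only on the law of $\xi$, and the sum over $k$ telescopes. For $t\ge\eta$, the law of $\xi$ under $\pi_{t,1}$ equals its law under $\pi_{t-\eta,0}$ plus $\eta\Gamma_J$.

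The norm is $\Delta$-Lipschitz in each $\xi_i$, and $\Gamma_J$ has total mass zero. Changing the law of one coordinate at a time, we get
$$|\Phi(\pi_{t,1})-\Phi(\pi_{t-\eta,0})|\le CN\Delta2^{-J}a\le C\Delta\sqrt n\le Cn\mathcal M_n^\circ .$$
Summing over $t=\eta,2\eta,\dots,1/4$ yields
$$\Phi(\pi_{1/4,0})-\Phi(\pi_{0,0})\le CJn\mathcal M_n^\circ .$$

By (8), $\Phi(\pi_{1/4,0})\ge aS(N)/4$. By Lemma 8(ii),
$$\Phi(\pi_{0,0})\le11\sqrt{\eta JC_1}\,aS(N)\le aS(N)/8 .$$
Since $aS(N)\ge nR_N$, Step 1 follows. It can be rewritten as
$$r(N_0)\le C\sqrt{n\log^3n}\;\mathcal M_n^\circ. \tag{9}$$

*Step 2: larger samples.* Let $N_0\le N\le n^4$, and apply Lemma 10 with $a=\lambda=n/N\le1/D$. Then $\|\Gamma\|_1\le Ca^2D^2$ and $\int|\xi|\,d|\Gamma|\le Ca^2D$.

Let $B$ be $|\Gamma|$ plus an atom at $a$ or $-a$ that makes it centered. Its mass is at most $CaD$ and its second moment is at most $Ca^2$. For a small constant $\eta$ and $c_0:=1-\eta\|B\|_1$, put
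$$\pi:=\delta_a\otimes(c_0\delta_0+\eta B+\eta A_a),\qquad \pi':=\delta_a\otimes(c_0\delta_0+\eta B+\eta\Gamma).$$
These priors satisfy the conditions of Lemma 9.

By (8), $\Phi(\pi)\ge\eta nR_N$. Under $\pi'$ we have $N\Pr(\xi\ne0)\le NaD\le N_0$. So Lemma 8(ii) gives $\Phi(\pi')\le Cr(N_0)\,n/\sqrt N$. Therefore
$$R_N\le C\mathcal M_n^\circ+C\,r(N_0)/\sqrt N .$$
By Lemma 8(i), this bound extends to $N<N_0$ and to $N>n^4$. Combine it with (9) and Lemma 8(iii). ∎

### C. Sharpness

*Proof of Theorem 7:* For bounded $n$, any nontrivial class on two points will do, by Lemma 8. So let $n$ be large, and put $\ell:=\log n$, $k:=\lceil\sqrt n\rceil$ and $m:=n^{1/4}$.

*The class.* Define
$$\Psi(x):=\int_0^\infty(1-\cos sx)\frac{\log(1+s)}{s^3}\,ds .$$
The function $\log(1+s)/s=\int_0^1(1+vs)^{-1}dv$ is a mixture of exponentials $e^{-ys}$. The integral $\int_0^\infty(1-\cos sx)e^{-ys}s^{-2}ds$ has second derivative $y/(y^2+x^2)$ in $x$. Hence $\Psi$ is convex.

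We need two estimates:
$$\frac{x^2}6\log^2\Big(1+\frac1{|x|}\Big)\le\Psi(x)\le2|x|, \tag{10}$$
$$\int_0^\infty(1-\cos sx)\frac{\log(1+s)}{s^2}\,ds\le C\sqrt{\Psi(x)}. \tag{11}$$
For (10), use $1-\cos v\ge v^2/3$ on $[0,1]$ and $\log(1+s)\le s$. For (11), take $x>0$ and substitute $v=sx$.

- If $x\le1$, use $\log(1+v/x)\le\log(1+1/x)+\log(1+v)$ together with (10).
- If $x\ge1$, use $\log(1+v/x)\le\sqrt{v/x}$ together with $\Psi(x)\ge x\Psi(1)$.

Equip $\mathbb R^k$ with the Orlicz norm
$$\|\theta\|_\Psi:=\inf\Big\{t>0:\sum_j\Psi(\theta_j/t)\le m\Big\}.$$
Let $M:=\{0,\dots,k\}$ and $o:=0$. Let $\mathcal F$ be the dual unit ball, with each function extended by $f(0)=0$. Then $\gamma_{\mathcal F}(P,Q)=\|(P(j)-Q(j))_{j\ge1}\|_\Psi$.

By (10), $S(k)\ge\|(1,\dots,1)\|_\Psi\ge\ell\sqrt{k/m}/20$. Lemma 8 then gives $\mathcal E_N\ge c\ell/\sqrt{mN}$ for $N\ge n$. It remains to show that
$$\mathcal M_n\le\frac{C\delta}n,\qquad\delta:=\sqrt{\frac n{m\ell}} .$$

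*The estimator.* Draw two subsamples of independent Poisson$(n/4)$ sizes from each sample. If the data do not suffice, output $0$; this has probability at most $e^{-cn}$. The auxiliary randomness can be averaged out without increasing the risk.

We may thus work with independent Poisson counts $X_j,X_j'$ of mean $nP(j)/4$ and $Y_j,Y_j'$ of mean $nQ(j)/4$. Put $\theta_j:=\mathbb E(X_j-Y_j)$ and $\lambda_j:=\mathbb E(X_j+Y_j)$. The target is $4t_*/n$, where $t_*:=\|\theta\|_\Psi\le n$.

Let $\Lambda_j:=2(X'_j+Y'_j)+24\ell$. By Chernoff's bound, with probability at least $1-2n^{-2}$ we have $\Lambda_j\ge\lambda_j$ for all $j$ and $\sum_j\Lambda_j\le3n$. Condition on primed counts with these properties, and put $b_j:=\sqrt{8\Lambda_j/\ell}$. Then $\sum_jb_j^2\le24m\delta^2$.

For $1\le t\le n$, we estimate $G(t):=m^{-1}\sum_j\Psi(\theta_j/t)$ by
$$\hat G(t):=\frac1m\sum_j\int_{n^{-3}}^{t/b_j}\Big(1-\operatorname{Re}\big[(1+\mathrm is/t)^{X_j}(1-\mathrm is/t)^{Y_j}\big]\Big)\frac{\log(1+s)}{s^3}\,ds .$$
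Finally, put $\hat t:=\int_1^n1\{\hat G(t)>1\}\,dt$.

*Variance and bias.* With $z=s/t$, the product in square brackets has mean $e^{\mathrm iz\theta_j}$. Its variance is $e^{z^2\lambda_j}-1\le z^2\lambda_jn^{1/8}$, because $z^2\lambda_j\le\ell/8$. Minkowski's inequality and independence give
$$\operatorname{Var}\hat G(t)\le\frac{Cn^{9/8}\ell^2}{m^2t^2}\le\frac{C\delta^2}{t^2}.$$

The bias comes from the omitted values of $s$. Those below $n^{-3}$ contribute at most $\delta/t$. For $s\ge t/b_j$ we use $1/s\le b_j/t$, then (11), and then the Cauchy–Schwarz inequality. This gives
$$0\le G(t)-\mathbb E\hat G(t)\le\frac\delta t+\frac Cm\sum_j\frac{b_j}t\sqrt{\Psi(\theta_j/t)}\le C_2\frac\delta t\,\big(1+G(t)\big).$$

*The risk.* If $t>t_*$, convexity gives $G(t)\le t_*/t$. Hence $1-\mathbb E\hat G(t)\ge(t-t_*)/t$.

If $2C_2\delta\le t\le t_*-8C_2\delta$, convexity gives $G(t)\ge t_*/t$. Hence
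$$\mathbb E\hat G(t)-1\ge(G(t)-1)\Big(1-\frac{C_2\delta}t\Big)-\frac{2C_2\delta}t\ge\frac{t_*-t}{4t}.$$

In both cases, Chebyshev's inequality shows that $1\{\hat G(t)>1\}$ differs from $1\{t<t_*\}$ with probability at most $C\delta^2/(t-t_*)^2$. Integrating in $t$ gives $\mathbb E|\hat t-t_*|\le C\delta$. The excluded events contribute $O(1/n)$, since $\hat t$ and $t_*$ lie in $[0,n]$. So $4\hat t/n$ has risk at most $C\delta/n$. ∎

### D. Relation to Binary Classification

Let $\mathcal F=-\mathcal F$, and let $P$ and $Q$ be class-conditional distributions. As shown in [1], $-\gamma_{\mathcal F}(P,Q)$ is the optimal risk over $\mathcal F$ for a linear loss. Empirical risk minimization with $N$ examples per class has expected excess risk at most $8R_N$.

Theorem 6 therefore has the following reading. If the optimal risk can be estimated to accuracy $\varepsilon$ from $n$ examples per class, then it can be attained to accuracy $C\varepsilon$ from $n\log^3n$ examples per class.

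## IV. Conclusion & Discussion

We identified the limit of the normalized empirical Wasserstein distance and Dudley metric in the plane, for all norms and all compactly supported distributions. We also determined the largest advantage that any estimator of any IPM can have over the plug-in estimator. It is $\log^3n$ in sample size and $(\log n)^{3/2}$ in risk.

These results do not determine the minimax risk of each individual IPM up to constants. For $W$ on the square, they place it between $n^{-1/2}$ and $\sqrt{\log n/n}$. Theorem 1 also suggests that the planar constant for the cost $\|x-y\|^s$, $s>1$, is governed by the same equation for $V$ with initial value $\|\cdot\|^s$. We have not proved this.

## Appendix A: Proof of Lemma 3

We use a comparison principle. Let $v$ be continuous on a convex body $K'\subset K$ and zero on $\partial K'$. Suppose that inside $K'$ it is smooth, positive and concave, with $v^2\det D^2v\le4$.Then $v\le w$. Indeed, at a positive maximum of $v-w$ we would have $D^2v\preceq D^2w\prec0$. This would give $\det D^2v\ge4/w^2>4/v^2$, a contradiction.

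(i) By uniqueness, $w$ is even, and $\lambda w(\cdot/\lambda)$ is the solution on $\lambda K$. An even concave function is maximal at $0$. Monotonicity follows from comparison.

(ii) Average the norm over small rotations against a smooth density. Multiply by a constant close to $1$, and add a small multiple of $|\cdot|$. The last operation replaces $K$ by its Minkowski sum with a disc.

(iii) On a disc in $K$ with center $q_0$ and radius $r$, the function $v(q):=r(1-|q-q_0|^2/r^2)^{3/4}$ satisfies
$$v^2\det D^2v=\frac94\Big(1-\frac{|q-q_0|^2}{2r^2}\Big)<4 .$$
By comparison, $w$ has infinite inward slope at every boundary point of $K$.

The maximum defining $V$ is therefore attained at an interior point $q$, where $u=-\sqrt t\,\nabla w(q)$. The implicit function theorem shows that $V$ is smooth, with
$$D^2V=\big(-\sqrt t\,D^2w(q)\big)^{-1},\qquad \partial_tV=\frac{w(q)}{2\sqrt t}.$$
The stated properties of $V$ now follow from (1). The last inequality is Taylor's formula for $|y|\le|u|/2$, and the triangle inequality otherwise. ∎

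## Appendix B: Proof of Lemma 4

We may take $\theta=1$. Since $\Pi$ is dominated by the identity, $\mathbb E\|\sum_cZ_cv_c\|^2\le\sum_c\|v_c\|^2$ for vectors $v_c$ in any Hilbert space.

Fix a small $\delta>0$, and let $L$ be large compared with $1/\delta$. Constants $C$ depend on $\mathcal H$, and constants $C_\delta$ also depend on $\delta$. Put $|x|_H:=(x\cdot Hx)^{1/2}(\det H)^{-1/4}$, so that $\{|x|_H\le r\}$ has area $\pi r^2$.

Call a cell $c$, with center $x_c$, *inner* if its distance from $\partial I$ is at least $C_0\delta$. Here $C_0$ is large enough that all functions centered at $x_c$ below are supported inside $I$. The proportion of cells that are not inner is at most $C\delta$.

*Flows.* A bounded density $h$ with integral zero on a square of side $s$ is carried by a field supported in that square and bounded by $Cs\|h\|_\infty$. To see this, integrate in one coordinate and then in the other.

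We construct fields $U_c$ that carry $L^21_c-1_I$, and put $u_z:=L^{-1}\sum_cz_cU_c$.

If $c$ is not inner, apply the preceding observation along the chain of dyadic squares from $c$ to $I$. This gives $|U_c(x)|\le C/(|x-x_c|+1/L)$, so $\int|U_c|^2\le C\log L$.

If $c$ is inner, put $\chi(r):=\min(L^2r^2,1)-\min(r^2/\delta^2,1)$ and
$$R(x):=-\frac{\chi(|x|_H)}{2\pi|x|_H^2}\,x .$$
This field carries the difference of the uniform laws on $\{|x|_H\le1/L\}$ and $\{|x|_H\le\delta\}$. It satisfies
$$\int R\cdot HR=\frac{\sqrt{\det H}}{2\pi}\int_0^\delta\frac{\chi(r)^2}r\,dr\le2\tau\sqrt{\det H}.$$
Moreover, $|DR(x)|\le C(|x|+1/L)^{-2}$. So $R(\cdot-x_c)$ is within $C$ of its cell averages in $L^2$.

Let $U_c$ be $R(\cdot-x_c)$ plus two corrections. The first accounts for the difference between the uniform laws on $c$ and on the small ellipse. The second does the same for the large ellipse and $I$. By the observation above, their $L^2$ norms are at most $C$ and $C_\delta$. Consequently
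$$\mathbb E\!\int u_Z\cdot Hu_Z\le2\tau\sqrt{\det H}+C\delta\tau+C_\delta\sqrt\tau,\qquad \mathbb E\!\int|u_Z-\bar u_Z|^2\le C\delta\tau+C_\delta .$$
Averaging does not increase the first integral. Taking $\delta$ small and then $L$ large gives (2).

*Test functions.* Let $G$ be a mollification at scale $1/L$ of
$$\frac1{2\pi}\min\Big(\log_+\frac\delta{|x|_{H^{-1}}},\ \log(\delta L)\Big).$$
Direct integration and Jensen's inequality give $\int\nabla G\cdot H\nabla G\le2\tau\sqrt{\det H}$. Also $\int G\le C$, and $G(\cdot-x_c)\ge2\tau-C_\delta$ on $c$.

Put $g_z:=L^{-1}\sum_{c\text{ inner}}z_cG(\cdot-x_c)$. The second bound in (3) is immediate. For the first,
$$\mathbb E\!\int g_Z\zeta_Z=L^{-2}\sum_{c\text{ inner}}\Big(L^2\!\int_cG(\cdot-x_c)-\int G\Big)\ge(1-C\delta)(2\tau-C_\delta).$$
The pointwise bounds on $u_z$ and $g_z$ are clear from the constructions. ∎

## Appendix C: Proof of Lemma 8

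Adding the point $o$ shows that $S$ is nondecreasing. Writing a sum of $N+1$ terms through its subsums of $N$ terms shows that $R_N$ is nonincreasing. Hence $S(k)\le(1+k/m)S(m)$ for all $k\ge0$ and $m\ge1$.

A sum of $k$ random signs is symmetric, and its mean absolute value is at least $\sqrt{k/3}$. Repeat each $x_i$ exactly $k_i$ times. Jensen's inequality and the contraction principle then give
$$\mathbb E\Big\|\sum_i\sigma_ic_i\delta_{x_i}\Big\|\le\sqrt3\,b\,S\Big(\sum_ik_i\Big)\qquad\text{whenever }|c_i|\le b\sqrt{k_i}. \tag{12}$$

(i) By (12), $\sqrt k\,S(N)\le\sqrt3\,S(kN)$. Take $k=\lfloor N'/N\rfloor$. Also $r(1)=\sup_x\|\delta_x\|\ge\Delta/2$.

(ii) Symmetrize, at the cost of a factor $2$. Apply (12) conditionally, with $b^2:=\sum_i\mathbb E\xi_i^2/m$ and $k_i:=\lceil\xi_i^2/b^2\rceil$. Since $\mathbb E\sum_ik_i\le2m$, the result is at most $6\sqrt3\,b\,S(m)$.

(iii) The upper bound on $\mathcal E_N$ follows from symmetrization, as in [1].

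For the lower bound, take $P=Q=\frac12\delta_o+\frac1{2N}\sum_j\delta_{x_j}$. Pair the two samples and symmetrize the differences. For each index $j$, keep only the first pair of the form $(x_j,o)$. Discarding terms lowers the expected norm. Each $j$ is kept with probability at least $1-e^{-1/4}>1/5$, so Jensen's inequality gives $\mathcal E_N\ge R_N/5$.

Finally, choose $x,y$ with $\|\delta_x-\delta_y\|\ge\Delta/2$. Take $Q=\delta_y$ and $P=t\delta_x+(1-t)\delta_y$. Estimating $\gamma_{\mathcal F}(P,Q)$ is then equivalent to estimating the Bernoulli parameter $t$, for which the minimax risk is at least $c/\sqrt n$. ∎

## Appendix D: Proof of Lemma 9

Draw $(\lambda_i,\xi_i)$ from either prior. Let $P$ and $Q$ be the normalizations of
$$4n\delta_o+\sum_i(\lambda_i+\xi_i)\delta_{x_i}\qquad\text{and}\qquad4n\delta_o+\sum_i\lambda_i\delta_{x_i}.$$
Let $T$ be the mass of the second measure, and put $V:=\|\sum_i\xi_i\delta_{x_i}\|$. Then
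$$\mathbb ET\le14n,\qquad|T\gamma_{\mathcal F}(P,Q)-V|\le\Delta\Big|\sum_i\xi_i\Big| .$$
The last bound has mean at most $C\Delta\sqrt n$. By the Efron–Stein inequality, $\operatorname{Var}V\le10\Delta^2n$.

Suppose that we observe the pairs $(\lambda_i,Z_i)$ and an independent $Z_0\sim\operatorname{Poi}(4n)$. The $\lambda_i$ determine $Q$ and $T$. List $Z_0$ copies of $o$ and $Z_i$ copies of each $x_i$ in random order. Given its length, this list is an i.i.d. sample from $P$. It is shorter than $n$ with probability at most $1/(2n)$.

For each of the finitely many possible $Q$, fix an estimator with risk at most $2\mathcal M_n^\circ$. Let $\hat V$ be $T$ times its value on the first $n$ entries, or $0$ if the list is too short. By Lemma 8(iii),
$$\mathbb E|\hat V-\Phi(\pi)|\le Cn\mathcal M_n^\circ+C\Delta\sqrt n\le Cn\mathcal M_n^\circ ,$$
and the same holds for $\pi'$.

The statistic $\hat V$ is the same in both cases, and the two laws of the observations share a common part of mass at least $1/2$. Integrating the triangle inequality over this part proves the claim. ∎

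## Appendix E: Proof of Lemma 10

Let $\phi$ be an even real Schwartz function whose Fourier transform equals $1$ on $[-1,1]$. Put $\omega:=\sqrt D$ and $\phi_\omega(u):=\omega\phi(\omega u)$. For $t\ge0$, let
$$k(t,u):=\tfrac12\big(\phi_\omega(\sqrt t-u)+\phi_\omega(\sqrt t+u)\big).$$
Let $\Gamma$ be the image, under $u\mapsto u^2-\lambda$, of the signed density
$$k_0(u):=k(\lambda+a,u)+k(\lambda-a,u)-2k(\lambda,u).$$
If $g$ has polynomial growth and $h(u):=g(u^2-\lambda)$, then
$$\int g\,d(\Gamma-A_a)=\int(\phi_\omega*h-h)\big(\sqrt{\lambda+\xi}\big)\,dA_a(\xi). \tag{13}$$
Convolution with $\phi_\omega$ preserves polynomials. So $\Gamma$ has zero mass and zero mean.

*The moment bound.* For fixed $v$, put $e(y):=\frac12(\phi(y-v)+\phi(y+v))$. With $y=\sqrt s$,
$$\partial_s^2e(\sqrt s)=\frac{ye''(y)-e'(y)}{4y^3}.$$
Since $e$ is even, the numerator is at most $y^3\sup_{[0,1]}|e''''|$ in absolute value when $y\le1$. Hence, for all $s\ge0$,
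$$|\partial_s^2e(\sqrt s)|\le C(1+s)^{-1}\big(1+|\sqrt s-|v||\big)^{-6}.$$

Take $v=\omega u$ and $|s-D\lambda|\le aD\le1$. With $z:=\omega\,\big||u|-\sqrt\lambda\big|$, we obtain
$$|k_0(u)|\le C\omega\,\frac{a^2}{b^2}\,(1+z)^{-6},\qquad|u^2-\lambda|\le b(1+z)^2 .$$
Integration in $u$ gives the first bound of the lemma.

*The Poisson bound.* For $|\psi|\le1$, the function
$$h(u):=\sum_{j\ge0}\psi(j)\,e^{-u^2}\frac{u^{2j}}{j!}$$
is entire and satisfies $|h(u)|\le e^{2(\operatorname{Im}u)^2}$. Cauchy's estimate on circles of radius $\sqrt l$ gives $\sup_{\mathbb R}|h^{(l)}|\le(e^2\sqrt l)^l$.

We finish with the usual argument for Bohr's inequality. Choose $\chi\in L^1$ whose Fourier transform is $1/(\mathrm is)$ for $|s|\ge1/2$, and put $\chi_\omega(u):=\omega\chi(\omega u)$. Comparing Fourier transforms,
$$h-\phi_\omega*h=\omega^{-l}\,(\delta_0-\phi_\omega)*\chi_\omega^{*l}*h^{(l)} .$$
The right side is bounded by $C(C\sqrt{l/D})^l$. Taking $l=\lfloor cD\rfloor$ with $c$ small gives $Ce^{-cD}$. Apply (13) and take the supremum over $\psi$. ∎

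## Appendix F: Supplementary Results

**Theorem 11 ([22]; see also [23]).** *Let $\Omega\subset\mathbb R^2$ be bounded, open and convex. There is a unique convex function $u\in C^\infty(\Omega)\cap C(\bar\Omega)$, negative in $\Omega$ and zero on $\partial\Omega$, such that $\det D^2u=|u|^{-2}$.*

The solution of (1) is $w=-\sqrt2\,u$.

**Theorem 12 ([3], [4]).** *For every distribution $P$ on $[0,1]^2$ and every $n\ge1$, $\mathbb EW(P_n,P)\le C\sqrt{\log(n+1)/n}$, where $C$ depends only on the norm.*

Symmetrization, the contraction principle, and the inequalities of McDiarmid and Efron–Stein are used in their standard forms [24].
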